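\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\var}{\mathrm{var}}

\begin{document}
\title{Super-expanders in Banach spaces of nontrivial type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a sequence of graphs of bounded degree that is an expander with respect to every uniformly convex Banach space and that nevertheless embeds coarsely, for every $p<2$, into a Banach space of type $p$.

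Uniform convexity and nontrivial type therefore give different notions of expander, and different classes of coarsely embeddable metric spaces of bounded geometry. The graphs are assembled from finite pieces of Kalton's interlacing graphs. The spaces are obtained by real interpolation on graphs that are only locally tree-like.
\end{abstract}
\maketitle

\section{Introduction}

Banach spaces are complex; the real case follows by complexification. Graphs are finite and simple unless we say otherwise.

A Banach space can be tested against a graph. If $G$ is a connected graph with vertex set $V$, and $f\colon V\to Y$ is a Banach space valued map with mean $\bar f$, we put
\[ \cD_G(f)=\sum_{uv\text{ edge}}\|f(u)-f(v)\|^2 .\]
We denote by $\gamma(G,Y)$ the best constant in the Poincar\'e inequality
\[ \sum_{v\in V}\|f(v)-\bar f\|^2\leq \gamma(G,Y)\,\cD_G(f).\]
Its square root is the norm of $T\otimes \mathrm{id}_Y$ for an operator $T$ between subspaces of $\ell_2$ spaces. Deciding which geometric properties of $Y$ bound $\gamma(G,Y)$ is thus a case of the problem studied by de la Salle \cite{dlS}, that of deciding when one family of vector-valued inequalities implies another. It is one of the cases that motivated his work.

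\begin{defn}
Let $(\cG_n)$ be connected graphs of uniformly bounded degree whose sizes tend to infinity. The sequence is an \emph{expander with respect to $Y$} if $\sup_n\gamma(\cG_n,Y)<\infty$. It is a \emph{super-expander} if this holds for every uniformly convex $Y$, or equivalently for every superreflexive $Y$. It \emph{embeds coarsely} into $X$ if there are maps $F_n\colon\cG_n\to X$, a constant $C$ and a function $\rho$ tending to infinity such that, for all $n,u,v$,
\[ \rho(d(u,v))\leq\|F_n(u)-F_n(v)\|\leq C\,d(u,v).\]
\end{defn}

A sequence that embeds coarsely into $X$ is not an expander with respect to $X$.

Two large classes of Banach spaces are known to admit a common expander: the superreflexive spaces, and the spaces of nontrivial type. The second class is strictly larger, by a theorem of James. Our main result is that expanders detect the difference.

\begin{thm}\label{thm:main}
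There is a sequence $(\cG_n)$ of graphs such that
\begin{enumerate}[(i)]
\item $(\cG_n)$ is a super-expander;
\item for every $p<2$, $(\cG_n)$ embeds coarsely into a reflexive Banach space of type $p$.
\end{enumerate}
\end{thm}

It is asked in \cite[\S 2.4]{dlS}, following \cite{MN}, whether every expander is an expander with respect to all spaces of nontrivial type. Theorem~\ref{thm:main} shows that this fails even for super-expanders, and even for type arbitrarily close to $2$. Its substance is that (i) and (ii) hold for the same graphs, which gives the following separation.

\begin{cor}\label{cor:geometry}
There is an infinite connected graph of bounded degree that embeds coarsely into a space of type $p$ for every $p<2$, and into no superreflexive space.
\end{cor}

Here is the idea. Kalton \cite{Kal} found graphs in which certain distant pairs of vertices are, for a reflexive target, hardly farther apart than neighbours. For a nonreflexive target these pairs can stay far apart. His graphs have unbounded degree and are not expanders, so we use them only as connectors. We cut each vertex of a super-expander $H$ into \emph{ports}, one for each edge. We then tie the ports together with copies of a piece of Kalton's graph, so that two ports of the same vertex form a distant pair. A uniformly convex target cannot pull these ports apart, and for such a target the new graph expands as well as $H$.

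A suitable target of type $p$ can pull them apart. If the copies are placed generically, the short cycles of $H$ then stop mattering, and what remains looks locally like a tree of connectors. The analytic part of the proof constructs a norm of type $p$ adapted to this structure (Proposition~\ref{prop:norm}). This embeds the graph at one scale. To reach all scales we nest the construction, taking a power of the graph between two steps so that the Poincar\'e constants do not accumulate.

\subsection*{Notation}
The letter $C$ denotes a constant that may change from line to line. It is absolute in Sections~\ref{sec:prelim} and~\ref{sec:graphs}. We write $[A]^k$ for the set of increasing $k$-tuples of elements of $A\subset\N$, and $\sigma=(\sigma_i)$ for independent uniform signs. If a construction produces an edge twice we keep one copy, which changes $\cD_G$ by at most a factor $2$.

\subsection*{Organization of the paper}
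Section~\ref{sec:background} lists the results that we use and discusses earlier work. Section~\ref{sec:prelim} contains three lemmas on graphs. The graphs $\cG_n$ are built in Section~\ref{sec:graphs}, where (i) is proved. The spaces are built in Section~\ref{sec:spaces}, where (ii) and Corollary~\ref{cor:geometry} are proved. Section~\ref{sec:duality} restates the result in the duality of \cite{dlS}.

\section{Background and motivation}\label{sec:background}

\subsection{Reminders on Banach space geometry}\label{subsec:reminders}
Let $\cC_j$ be the class of spaces whose modulus of convexity satisfies $\delta(\varepsilon)\geq(\varepsilon/4)^j$ on $(0,2]$. These classes increase with $j$, and every superreflexive space is isomorphic to a member of one of them \cite{Pi75}. The $\ell_2$-sums of spaces in $\cC_j$ have a common modulus of convexity \cite{Day}. Ultraproducts of such sums are therefore uniformly convex, hence reflexive.

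For an integer $\nu$, let $\tau_\nu(X)$ be the best constant in
\[ \E\Big\|\sum_{i=1}^\nu\sigma_ix_i\Big\|^2\leq\tau_\nu(X)^2\sum_{i=1}^\nu\|x_i\|^2 .\]
We have $\tau_\nu(X)\leq\sqrt\nu$, and the constant of an $\ell_2$-sum is the supremum of the constants of the summands. If $\tau_\nu(X)\leq\nu^\alpha$ for a single $\nu\geq2$, then $X$ has type $p$ whenever $1/p>1/2+\alpha$. This is Pisier's submultiplicativity argument \cite{Pi73}. We also use Kahane's inequality and the basic properties of complex interpolation \cite{BL}.

James constructed a nonreflexive space $Z$ of type $2$ \cite{Ja78}. By his characterization of reflexivity \cite{Ja64}, there is a constant $A_0\geq1$ such that for every $N$ one can find $\zeta_1,\dots,\zeta_N\in Z$ and $\zeta_1^*,\dots,\zeta_N^*\in Z^*$ with
\begin{equation}\label{eq:james}
\|\zeta_s\|,\|\zeta_t^*\|\leq A_0,\qquad \zeta_t^*(\zeta_s)=1_{s\leq t}.
\end{equation}

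\subsection{Expanders with respect to classes of spaces}
Super-expanders first appeared as obstructions to the hypothesis of the theorem of Kasparov and Yu \cite{KY}, which proves the coarse Novikov conjecture for spaces of bounded geometry that embed coarsely into a uniformly convex space. They were constructed by Lafforgue \cite{La08} and, by an iteration based on uniform convexity, by Mendel and Naor \cite{MN}. Lafforgue's graphs are expanders with respect to all spaces of nontrivial type \cite{La09}. Oppenheim \cite{Opp} proved that the Cayley graphs of $\mathrm{SL}_3(\Z/q\Z)$ are super-expanders, and Yao \cite{Yao} recently proved strong property (T) for $\mathrm{SL}_3(\Z)$ with respect to nontrivial type. So in these algebraic examples type turned out to be enough.

For some targets every ordinary expander will do. This is so for spaces of finite cotype with an unconditional basis \cite{Oz} and for uniformly curved spaces \cite{Pi10}. It was recorded as open in \cite{BGL} whether a space of finite cotype can coarsely contain an expander. The preprint \cite{Cot} has since produced a space of finite cotype that coarsely contains every separable metric space. By Lafforgue's theorem, such a space has trivial type.

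The closest earlier result to Corollary~\ref{cor:geometry} is Kalton's \cite{Kal}: a nonreflexive space of nontrivial type does not embed coarsely into a reflexive space. The obstruction there is a family of graphs of infinite degree, and it does not give a statement about bounded geometry or about expanders.

\subsection{Where the ideas come from}
The argument with iterated limits in Lemma~\ref{lem:kalton} is Kalton's. Passing from it to an averaged inequality by separation is in the spirit of \cite{dlS}. Alternating powers with replacement products is the scheme of \cite{RVW,MN}. Lemma~\ref{lem:paths} is a switching argument of the Erd\H{o}s--Sachs kind \cite{ES}. The norm of Proposition~\ref{prop:norm} is modelled on the spaces of Pisier and Xu \cite{PX}, who interpolated between bounded variation and the sup norm on a line. The kernel of \S\ref{subsec:scale} is a relative of Haagerup's multipliers on free groups \cite{Haa}.

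\section{Preliminaries}\label{sec:prelim}

\subsection{Super-expanders of every size}

\begin{lem}\label{lem:L}
There are an integer $d\geq3$ and, for every $s\geq1$, a connected graph $L_s$ with $s$ vertices and degree at most $d-1$, such that
\[ \gamma_0(Y):=1+\sup_s\gamma(L_s,Y)<\infty\]
for every superreflexive $Y$.
\end{lem}
\begin{proof}
By \cite{Opp}, the Cayley graphs of $\mathrm{SL}_3(\Z/2^i\Z)$ with respect to the elementary matrices form a super-expander. They have $168\cdot256^{i-1}$ vertices. Attaching at most $255$ leaves to each vertex gives every size $s\geq168$, and changes the Poincar\'e constant by a bounded factor. For $s<168$ take a path.
\end{proof}

We fix $d$ from now on.

\subsection{On powers of a graph}

\begin{lem}\label{lem:power}
For every $j\geq1$ there is a finite set $W_j$ with the following property. To every connected graph $G$ of degree at most $d+1$, with vertex set $V$, one can associate a graph $G^{[j]}$ of degree at most $d$ on $V\times W_j$ such that:
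\begin{enumerate}[(a)]
\item the fibres $\{x\}\times W_j$ are connected, the fibres over two adjacent vertices are joined by an edge, and adjacent vertices of $G^{[j]}$ lie over vertices at distance at most $j$;
\item $\gamma(G^{[j]},Y)\leq C|W_j|\gamma_0(Y)(1+\gamma(G,Y))$ for every superreflexive $Y$;
\item if $Y$ is uniformly convex and $\gamma(G,Y)\leq\gamma$, then $\gamma(G^{[j]},Y)\leq C_1\gamma_0(Y)$ as soon as $j$ is large enough in terms of $Y$ and $\gamma$. Here $C_1\geq1$ is absolute.
\end{enumerate}
\end{lem}
\begin{proof}
Colour the edges of $G$ properly with $q=2d+2$ colours. Let $\pi_c$ be the involution of $V$ that exchanges the ends of each edge of colour $c$. Take an alphabet of $2q$ letters, of which $q$ act on $V$ as $\pi_1,\dots,\pi_q$ and $q$ act as the identity. Let $W_j$ be the set of words of length $j$. The reversed word $\bar w$ acts as the inverse of $w$. Put a copy of $L_{|W_j|}$ on each fibre, and join $(x,w)$ to $(wx,\bar w)$ whenever $wx\neq x$. Then (a) holds.

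Let $f\colon V\times W_j\to Y$ have mean zero, and let $h(x)$ be its mean on the fibre over $x$. The Poincar\'e inequality in the fibres and the triangle inequality give
\begin{equation}\label{eq:power}
\sum_{x,w}\|f(x,w)-h(x)\|^2+\sum_{x,w}\|h(x)-h(wx)\|^2\leq C\gamma_0(Y)\cD_{G^{[j]}}(f).
\end{equation}
The second sum is at least $\cD_G(h)$, and (b) follows.

For (c), let $Pa=\frac1q\sum_c\frac12(a+a\circ\pi_c)$ on the mean zero functions in $\ell_2(V;Y)$. If $\|a\|=1$, the Poincar\'e inequality provides $c$ with $\|a-a\circ\pi_c\|^2\geq 2/(q\gamma)$. By the uniform convexity of $\ell_2(V;Y)$, we get $\|P\|\leq1-\delta$ for some $\delta>0$ depending only on $Y$ and $\gamma$. For large $j$ we thus have $\|P^j\|\leq\frac12$, so
\[ \|h\|^2\leq4\|h-P^jh\|^2\leq\frac4{|W_j|}\sum_{x,w}\|h(x)-h(wx)\|^2 .\]
We conclude by \eqref{eq:power}.
\end{proof}

\subsection{On adding paths without creating short cycles}

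\begin{lem}\label{lem:paths}
Let $\Sigma$ be a graph of degree at most $\Delta$, let $b,g\geq2$, and let $V_0$ be a set of vertices. Assume that $|V_0|$ is a multiple of $b$ and is larger than $(\Delta+2)^{g+1}$. Then one can add to $\Sigma$ disjoint paths with $b$ vertices each, covering $V_0$, so that no cycle of length at most $g$ contains a new edge. Here a double edge counts as a cycle of length $2$.
\end{lem}
\begin{proof}
Call the edges of $\Sigma$ red and the new edges blue. A cycle containing a blue edge is \emph{mixed}: it uses both colours. Choose the paths so that the numbers of mixed cycles of lengths $2,3,\dots,g$ form a lexicographically minimal sequence. Suppose that a shortest mixed cycle has length $\ell\leq g$. Let $v$ be a vertex where it changes colour, and choose $w\in V_0$ at distance more than $g$ from $v$.

Exchange the roles of $v$ and $w$ in the blue paths. That is, split $v$ into copies $v^r,v^b$ carrying its red and blue edges, do the same with $w$, and glue $v^r$ to $w^b$ and $w^r$ to $v^b$. In the split graph, no path of length at most $g$ joins a copy of $v$ to a copy of $w$. A path joining $v^r$ to $v^b$, or $w^r$ to $w^b$, has length at least $\ell$: if it is shorter, it closes up into a mixed cycle of the original graph.

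Consider a mixed cycle of length at most $\ell$ after the exchange. If it changed colour at a glued vertex, it would break into a path from $v^r$ to $v^b$ and a path from $w^r$ to $w^b$, and would have length at least $2\ell$. So it is a cycle of the split graph. For the same reason it does not contain both copies of $v$, or both copies of $w$. It is therefore a mixed cycle of the original graph that does not change colour at $v$. The exchange has created no mixed cycle of length at most $\ell$ and has destroyed one, a contradiction.
\end{proof}

\section{The graphs}\label{sec:graphs}

\subsection{An inequality for uniformly convex targets}
Two tuples $u,v\in[\N]^k$ are \emph{interlaced} if $u_1<v_1<u_2<\dots<u_k<v_k$, or if this holds with $u$ and $v$ exchanged. They are \emph{separated} if $u_k<v_1$ or $v_k<u_1$.

Fix an even integer $k\geq2$, and put
\[ r=3k(d-1),\quad h=r+3k-2,\quad I_0=\{0,3k,6k,\dots,r\},\quad I=I_0\cup\{1,r-1\}.\]
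Thus $|I_0|=d$ and $|I|=d+2$. For $s=(s_0<\dots<s_{h-1})\in[\N]^h$ and $0\leq i\leq r$, let
\[ s[i]=(s_i,s_{i+3},\dots,s_{i+3k-3})\in[\N]^k .\]
The tuples $s[i]$ and $s[i+1]$ are interlaced, and the $s[i]$ with $i\in I_0$ are pairwise separated. For a map $f$ defined on $k$-tuples, set
\begin{align*}
\alpha_f(s)&=\sum_{i,i'\in I}\|f(s[i])-f(s[i'])\|^2,\\
\beta_f(s)&=\|f(s[0])-f(s[1])\|^2+\|f(s[r-1])-f(s[r])\|^2 .
\end{align*}
The important feature of the next lemma is that the constant depends on neither $j$ nor $k$.

\begin{lem}\label{lem:kalton}
For every $j$ there is a nonempty finite family $T$ of elements of $[\N]^h$, with repetitions allowed, such that for every $Y\in\cC_j$ and every $f\colon[\N]^k\to Y$,
\[ \sum_{s\in T}\alpha_f(s)\leq8|I|^2\sum_{s\in T}\beta_f(s).\]
\end{lem}
\begin{proof}
Let $f$ range over the maps with values in finite $\ell_2$-sums of spaces in $\cC_j$. The functions $\alpha_f-4|I|^2\beta_f$, restricted to $[\{1,\dots,N\}]^h$, form a convex cone. Suppose that for some $N\geq h$ this cone contains no everywhere positive function. By separation, there is a probability measure against which all its elements have integral at most $0$. Replacing the weights by rational numbers within a factor $\sqrt2$ gives $T$.

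So suppose that for every $N$ there is such a map $f=f_N$ with
\begin{equation}\label{eq:fail}
\alpha_f(s)>4|I|^2\beta_f(s)\qquad\text{for all }s\in[\{1,\dots,N\}]^h .
\end{equation}
Every $3k$-tuple can be written $u_1<v_1<w_1<\dots<u_k<v_k<w_k$. Put $a=\|f(u)-f(v)\|$ and $b=\|f(v)-f(w)\|$. Colour the tuple according to the first of the following that holds: $b\geq2a$; $a\geq2b$; $a/2<b<2a$. By Ramsey's theorem, after passing to a subset and relabelling, we may assume that there is a single colour, with $N$ still arbitrarily large.

The colour applies to any two consecutive steps of a path $f(s[0]),\dots,f(s[r])$. With the first or the second colour, the length of this path is at most twice that of its last or its first step. This contradicts \eqref{eq:fail}. So all steps are nonzero, and consecutive steps are within a factor $2$ of each other.

Consider the tuples $s$ whose last $h-3k$ entries are the largest elements of $\{1,\dots,N\}$. They all have the same $s[r-1]$ and $s[r]$. Normalize $f$ so that $f(s[r])=0$ and $\|f(s[r-1])\|=1$. Let $A_N$ be the set of multiples of $3$ in $\{1,\dots,N-h\}$. Every element of $[A_N]^k$ is $s[0]$ for such an $s$, and every interlaced pair in $[A_N]^k$ is $\{s[0],s[1]\}$ for such an $s$. Hence $\|f\|\leq2^{r+1}$ on $[A_N]^k$, and interlaced pairs are mapped at distance at least $2^{-r}$.

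Take an ultraproduct over $N$ and relabel. We obtain a reflexive space $Y$ and a bounded map $f\colon[\N]^k\to Y$ such that $\alpha_f\geq4|I|^2\beta_f$ everywhere and interlaced pairs are mapped at distance at least $2^{-r}$.

Fix a free ultrafilter on $\N$. For a bounded function of an increasing tuple of integers, let $\lim$ denote the iterated limit along it, starting with the largest variable. Let $y$ be the iterated weak limit of $f$, and let $f^*(u)$ be a functional of norm at most $1$ that norms $f(u)-y$. For $u_1<v_1<\dots<u_k<v_k$, taking alternately weak limits in $Y$ and weak-$*$ limits in $Y^*$ gives $\lim\langle f^*(u),f(v)-y\rangle=0$. Therefore
\[ \lim\|f(u)-y\|=\lim\langle f^*(u),f(u)-f(v)\rangle\leq\lim\|f(u)-f(v)\|=:\delta .\]
It follows that $\lim\alpha_f\leq4|I|^2\delta^2$, whereas $\lim\beta_f=2\delta^2$. As $\delta>0$, this is a contradiction.
\end{proof}

\begin{prop}\label{prop:connector}
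For every $j$ and every even $k\geq2$ there are a finite set $T$, a connected graph $\Pi$ of degree at most $d$ on $T\times I$, and a \emph{position} in $[\N]^k$ for each vertex, such that:
\begin{enumerate}[(a)]
\item adjacent vertices have equal or interlaced positions;
\item for each $s\in T$, the positions of the vertices $(s,i)$, $i\in I_0$, are pairwise separated;
\item for every $Y\in\cC_j$ and $f\colon T\times I\to Y$,
\[ \sum_{s\in T}\sum_{i,i'\in I}\|f(s,i)-f(s,i')\|^2\leq C\gamma_0(Y)\cD_\Pi(f).\]
\end{enumerate}
\end{prop}
\begin{proof}
Take $T$ from Lemma~\ref{lem:kalton}, and give $(s,i)$ the position $s[i]$. Join $(s,0)$ to $(s,1)$ and $(s,r-1)$ to $(s,r)$. On each set of vertices sharing a position, put the graph of Lemma~\ref{lem:L} of the right size. Then (a) and (b) hold.

Let $\hat f(u)$ be the mean of $f$ over the vertices with position $u$, and $0$ if there is none. We have
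\[ \sum_{s,i}\|f(s,i)-\hat f(s[i])\|^2\leq\gamma_0(Y)\cD_\Pi(f).\]
Hence $\sum_s\beta_{\hat f}(s)\leq C\gamma_0(Y)\cD_\Pi(f)$, and Lemma~\ref{lem:kalton} applied to $\hat f$ gives (c).

By (c) for indicator functions, each connected component is a union of sets $\{s\}\times I$. We keep one component. It still satisfies (c), as one sees by extending $f$ by zero.
\end{proof}

We call $\Pi$ a \emph{connector}. Since it is connected, the inequality in (c) holds for every Banach space with a constant that depends only on $\Pi$. Thus $|T|\geq2$ if $k$ is large, and we may always assume this by repeating the family in Lemma~\ref{lem:kalton}.

Let $H$ be a connected graph of degree at most $d$ whose vertex set is partitioned into \emph{blocks}, each identified with $T$. We define a connected graph $H\circ\Pi$ of degree at most $d+1$ on $V(H)\times I$. The vertices $(v,i)$ are the \emph{ports} of $v$. The ports of each block carry a copy of $\Pi$, and so have positions. At each vertex of $H$, label the incident edges injectively by $I_0$. An edge $vv'$ with labels $i$ at $v$ and $i'$ at $v'$ gives an edge from $(v,i)$ to $(v',i')$, called a \emph{bridge}.

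If the inequality in (c) holds for $Y$ with a constant $c\geq1$, then
\begin{equation}\label{eq:circ}
\gamma(H\circ\Pi,Y)\leq Cc\,(1+\gamma(H,Y)).
\end{equation}
Indeed, let $a(v)$ be the mean of $f$ over the ports of $v$. Then $\sum_{v,i}\|f(v,i)-a(v)\|^2\leq c\,\cD_{H\circ\Pi}(f)$. Using the bridges, we get $\cD_H(a)\leq Cc\,\cD_{H\circ\Pi}(f)$, and we apply the Poincar\'e inequality of $H$ to $a$.

\subsection{The construction}\label{subsec:construction}
We first choose parameters by induction on $j$. Given $T_1,\dots,T_{j-1}$, put
\[ c_j=\prod_{i\leq j}3i|W_i|\ \prod_{i<j}4|T_i| .\]
Choose an even $k_j\geq3c_j2^{j^2}$. Let $(T_j,\Pi_j)$ be a connector for $j$ and $k_j$, and let $R_j=k_j(|T_j|+3)$. We identify the index sets $I$ for the various $k_j$.

Fix $n$, and an integer $g_n\geq4\max_{j\leq n}R_j$ whose value is chosen in \S\ref{subsec:proof}. Let $H_n=L_s$, where $s\geq n$ is a sufficiently large multiple of $|T_1|\cdots|T_n|$. Going down from $j=n$, define
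\[ G_j=H_j\circ\Pi_j,\qquad H_{j-1}=G_j^{[j]}\quad(\text{if }j\geq2),\qquad\text{and finally}\quad\cG_n=G_1 .\]
The dependence of $H_j$ and $G_j$ on $n$ is suppressed. It remains to say how the blocks are chosen.

Regard the vertex sets of all these graphs as disjoint. On their union we add, at each level $j$ and in the following order, three kinds of auxiliary edges:
\begin{itemize}
\item \emph{spines}: disjoint paths with $|T_j|$ vertices that cover $V(H_j)$. Their vertex sets are the blocks of $H_j$;
\item \emph{port edges}, which join each vertex of $H_j$ to its ports;
\item \emph{tails} (if $j\geq2$): for each vertex $x$ of $G_j$, a path that starts at $x$ and runs through $\{x\}\times W_j\subset V(H_{j-1})$.
\end{itemize}
The spines of level $j$ are given by Lemma~\ref{lem:paths} with $g=g_n$, applied to the union of $H_n,\dots,H_j$ and of the auxiliary edges added so far. All these unions have degree at most $2d+6$, so this is possible when $s$ is large.

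Let $S_j$ be the union of $H_j$ and of the auxiliary edges of levels at most $j$. Let $S_j'$ be the union of $G_j$ and of those edges of $S_j$ that have no endpoint in $V(H_j)$. Both graphs contain the vertex set of $\cG_n$.

\begin{lem}\label{lem:scaffold}
Let $1\leq j\leq n$.
\begin{enumerate}[(a)]
\item $S_j$ has degree at most $2d+6$, and its cycles of length at most $g_n$ lie in $H_j$.
\item Adjacent vertices of $\cG_n$ are at distance at most $c_j$ in $S'_j$.
\item There is $c'_j$, independent of $n$, such that $d_{\cG_n}\leq c'_j\,d_{S_j}$ on the vertices of $\cG_n$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) In a short cycle not contained in $H_j$, look at the auxiliary edge that was added last. It is not in a spine, by Lemma~\ref{lem:paths}. It is not a port edge or in a tail, because these were attached as pendant trees.

(b) Let $\ell(G)$ be the largest $S'_j$-distance between adjacent vertices of $G$. Then $\ell(G_j)=1$. Using the tails and Lemma~\ref{lem:power}(a), we get $\ell(H_{i-1})\leq2|W_i|+i\,\ell(G_i)$ for $2\leq i\leq j$. Using the port edges and the spines, we get $\ell(G_i)\leq2+|T_i|+\ell(H_i)$ for $i<j$. Hence $\ell(G_1)\leq c_j$.

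(c) Map $H_i$ into $G_i$, and $G_i$ into $H_{i-1}$, by choosing a point in each fibre. Since $\Pi_i$ is connected, and by Lemma~\ref{lem:power}(a), these maps have Lipschitz constants bounded in terms of $i$. The same goes for the diameters of the fibres, and of the set of ports of a block. Composing these maps retracts the vertex set of $S_j$ onto that of $G_1$, and sends each edge of $S_j$ to a pair at distance bounded in terms of $j$.
\end{proof}

\subsection{Proof of (i) in Theorem~\ref{thm:main}}
The graphs $\cG_n$ are connected, have degree at most $d+1$, and have at least $n$ vertices. By renorming, we may assume that $Y\in\cC_{j_0}$ for some $j_0$. Put $\gamma_1=C_1\gamma_0(Y)$.

By \eqref{eq:circ} and Proposition~\ref{prop:connector}(c), there is $\gamma_2$, depending only on $Y$, such that $\gamma(H_j,Y)\leq\gamma_1$ implies $\gamma(G_j,Y)\leq\gamma_2$ for every $j\geq j_0$. By Lemma~\ref{lem:power}(c), there is $j_1\geq\max(j_0,2)$ such that $\gamma(G_j,Y)\leq\gamma_2$ implies $\gamma(H_{j-1},Y)\leq\gamma_1$ for every $j\geq j_1$.

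Since $\gamma(H_n,Y)\leq\gamma_1$, downward induction gives $\gamma(G_{j_1},Y)\leq\gamma_2$ for every $n\geq j_1$. The remaining $2(j_1-1)$ steps cost factors independent of $n$, by Lemma~\ref{lem:power}(b) and \eqref{eq:circ}. Hence $\sup_n\gamma(\cG_n,Y)<\infty$. \qed

\section{The spaces}\label{sec:spaces}

In \S\S\ref{subsec:walks}--\ref{subsec:norm}, $S$ is a graph of degree at most $\Delta$, and $H$ is a subgraph that contains every cycle of $S$ of length at most $g$. Constants $C$ may depend on $\Delta$ and on the number $A$ introduced below. They never depend on $R$ or $g$.

\subsection{Understanding the admissible walks}\label{subsec:walks}
A walk is \emph{admissible} if it never traverses an edge back immediately, and never uses two edges of $H$ in succession. The reverse of an admissible walk is admissible.

Let $U$ be a subgraph with at most $g$ edges. Contracting each connected component of $U\cap H$ to a point gives a forest $F_U$, whose vertices we call \emph{nodes}. An admissible walk in $U$ uses at most one edge during each stay in a node. It therefore cannot leave a node along the edge by which it entered, and it projects to a path in $F_U$. Applying this to the union of two walks, we obtain
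\begin{equation}\label{eq:unique}
\parbox{0.82\textwidth}{two admissible walks with the same endpoints, and with at most $g/2$ edges each, are equal.}
\end{equation}

\begin{lem}\label{lem:marks}
Let $U$ be a subgraph with at most $g$ edges, which carry nonnegative masses of sum at most $t$. For every $\varepsilon>0$ one can mark at most $Ct/\varepsilon$ edges of $U$ so that the following holds for every oriented edge $e$. Consider the admissible walks in $U$ that begin with $e$ and whose edges, except possibly the last, are unmarked. Together they cover at most $C$ marked edges, and a set of unmarked edges of total mass at most $C\varepsilon$.
\end{lem}
\begin{proof}
Give the mass of each edge to a node containing one of its endpoints, and root the trees of $F_U$. Repeatedly select a lowest node whose remaining subtree has mass more than $\varepsilon$, and delete that subtree. Let $W$ consist of the selected nodes and their lowest common ancestors. Then $|W|\leq2t/\varepsilon$. Each component of $F_U\setminus W$ has mass at most $\varepsilon$, and is joined to $W$ by at most two edges.

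Mark the edges of $F_U$ that meet $W$ and lie on a path between two nodes of $W$. There are at most $2|W|$ of them. Mark also the edges of $U$ of mass more than $\varepsilon$.

Call an edge of $U$ \emph{special} if it has an endpoint in a node of $W$. All marked edges are special. A walk that leaves a node of $W$ along an unmarked edge never meets $W$ again. So the special edges of any of the walks in the statement are at most three consecutive edges. The first of them is $e$, or one of the at most two edges leaving the component that contains $e$. These walks therefore cover at most $2(1+\Delta+\Delta^2)$ special edges, and enter at most $C$ components of $F_U\setminus W$. Each of these components, and each unmarked special edge, has mass at most $\varepsilon$.
\end{proof}

\subsection{Approximating functionals}\label{subsec:approx}
Let $A\geq1$, and let $R\geq1$ be an integer with $4R\leq g$. Suppose that each oriented edge $e$ carries a finite dimensional Banach space $E_e$ with type $2$ constant at most $A$. Suppose also that each admissible walk $(e,e')$ with two edges carries an operator $E_e\to E_{e'}$. For an admissible walk $p$, let $B_p$ be the composition of these operators along $p$; it is the identity if $p$ has one edge. We assume that
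\begin{equation}\label{eq:system}
\|B_p\|\leq A\ \text{ for all }p,\qquad B_p=0\ \text{ if $p$ has more than $R$ edges.}
\end{equation}

Let $E=\bigoplus_eE_e$. On $E$ and on $E^*$, write $\|\cdot\|_q$ for the $\ell_q$-norm of the sequence of norms of the components. The given operators are the blocks of a nilpotent operator $B$ on $E$. Put
\[ \Phi=(1-B)^{-1},\qquad\|\Psi\|_{\var}=\|(1-B^*)\Psi\|_1\quad(\Psi\in E^*).\]
The blocks of $\Phi$ are sums of operators $B_p$, each with at most one nonzero term by \eqref{eq:unique}. Fix $M\geq1$, depending only on $\Delta$ and $R$, that bounds the number of walks of at most $R$ edges that begin or end with a given edge, and the number of edges within distance $2R$ of a given edge. Then
\begin{equation}\label{eq:Phi}
\|\Phi z\|_\infty\leq A\|z\|_1,\qquad\|\Phi z\|_\infty\leq AM\|z\|_\infty .
\end{equation}

On a line, a function of bounded variation is uniformly close to a step function with few steps. The next lemma is the analogue here. It is essential that one set $\cM$ serves for a whole random family of functionals.

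\begin{lem}\label{lem:approx}
Let $t,\varepsilon>0$ satisfy $M^2t/\varepsilon\leq g$. Let $\Psi$ be a random element of $E^*$, taking finitely many values, with $\E\|\Psi\|_{\var}\leq t$. There are a set $\cM$ of at most $Ct/\varepsilon$ oriented edges and a linear map $J\colon\bigoplus_{w\in\cM}E_w^*\to E^*$, neither of them random, such that
\begin{enumerate}[(a)]
\item $\|Jc\|_\infty\leq C\|c\|_\infty$ and $\|Jc\|_{\var}\leq C\|c\|_1$ for every $c$;
\item the remainder $\Psi'=\Psi-J(\Psi|_{\cM})$ satisfies
\[ \max_e\E\|\Psi'(e)\|\leq C\varepsilon,\qquad\E\|\Psi'\|_{\var}\leq Ct .\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $\lambda=(1-B^*)\Psi$ and $\mu(e)=\E\|\lambda(e)\|$. Then
\begin{equation}\label{eq:expansion}
\Psi(e)=\sum_pB_p^*\lambda(\text{last edge of }p),
\end{equation}
where $p$ ranges over the admissible walks that begin with $e$. Call $e$ \emph{heavy} if $\mu(e)>\varepsilon/M$. Let $U_1$ and $U$ consist of the edges within distance $R$ and $2R$ of a heavy edge. Then $U$ has at most $M^2t/\varepsilon\leq g$ edges.

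Apply Lemma~\ref{lem:marks} to $U$, the mass of an edge being the sum of $\mu$ over its two orientations. Let $\cM$ consist of the orientations of the marked edges that lie in $U_1$. Define
\[ (Jc)(e)=\sum_pB_p^*c(w),\]
where $p$ ranges over the admissible walks that begin with $e$, end with some $w\in\cM$, and have no marked edge before $w$. If $B_p\neq0$, such a walk lies in $U$. By Lemma~\ref{lem:marks} and \eqref{eq:unique}, the sum has at most $C$ nonzero terms. This is the first inequality in (a).

By construction $(1-B^*)Jc$ vanishes on unmarked edges. At a marked edge $w'$ it equals
\[ 1_{w'\in\cM}\,c(w')-\sum_pB_p^*c(w),\]
where $p$ has at least two edges, begins with $w'$, ends with some $w\in\cM$, and has no marked edge in between. Fix $w$ and reverse these walks. Lemma~\ref{lem:marks}, applied to each possible second edge, shows that at most $C$ of them have $B_p\neq0$. This gives the second inequality in (a).

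In \eqref{eq:expansion}, the walks whose first marked edge lies in $\cM$ contribute exactly $J(\Psi|_\cM)(e)$. So $\Psi'(e)$ is the sum over the other walks. Those that end with a non-heavy edge contribute at most $AM\cdot\varepsilon/M$ in expectation. Those that end with a heavy edge, and have $B_p\neq0$, lie in $U_1$. They thus contain no marked edge at all, and contribute at most $C\varepsilon$ in expectation by Lemma~\ref{lem:marks} and \eqref{eq:unique}. This is the first inequality in (b).

Finally, $(1-B^*)\Psi'$ agrees with $\lambda$ on unmarked edges. On each of the at most $Ct/\varepsilon$ marked edges, its expected norm is at most $C\varepsilon$ by the first inequality. Summing gives the second one.
\end{proof}

\subsection{A norm of almost Hilbertian type}\label{subsec:norm}

\begin{prop}\label{prop:norm}
For every integer $m\geq3$ there is $C_m\geq1$, depending only on $m,\Delta,A$, with the following property. If $\nu\geq2$ and $g\geq g_0(m,\Delta,A,\nu,R)$, then there is a norm $N$ on $E$ such that
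\[ C_m^{-1}\big(\|z\|_2+\|\Phi z\|_\infty\big)\leq N(z)\leq C_m\|z\|_1,\qquad\tau_\nu(E,N)\leq C_m\,\nu^{3/(2m)} .\]
\end{prop}
\begin{proof}
In this proof $C$ may also depend on $m$. For $t>0$ consider the norm
\begin{align*}
K_t(z)&=\inf\{\|z^0\|_1+t\|\Phi z^1\|_\infty : z=z^0+z^1\}\\
&=\max\{|\langle z,\Psi\rangle| : \|\Psi\|_\infty\leq1,\ \|\Psi\|_{\var}\leq t\}.
\end{align*}
The two expressions agree by duality, since $\langle z,\Psi\rangle=\langle\Phi z,(1-B^*)\Psi\rangle$. Note that $K_t(z)/t$ is nonincreasing in $t$. Define
\[ N(z)^2=\|z\|_2^2+\int_0^\infty K_t(z)^2\,t^{-2-2/m}\,dt .\]
By \eqref{eq:Phi}, $K_t(z)\leq\min(1,At)\|z\|_1$, and $K_t(z)\geq\|\Phi z\|_\infty/A$ for $t\geq1$. This gives the two bounds on $N$.

The term $\|z\|_2$ takes care of the large values of $t$, at which $S$ no longer looks like a tree. Let $z^0$ consist of the components of $z$ of norm more than $\|z\|_2/\sqrt t$. By \eqref{eq:Phi} we get $K_t(z)\leq(1+AM)\sqrt t\,\|z\|_2$. So there is $t_0$, depending only on $m,A,M$, such that
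\begin{equation}\label{eq:tail}
\int_{t_0}^\infty K_t(z)^2\,t^{-2-2/m}\,dt\leq\|z\|_2^2 .
\end{equation}

Now let $z_1,\dots,z_\nu\in E$ and $z_\sigma=\sum_i\sigma_iz_i$. Fix $t\leq t_0$. Choose a random functional $\Psi_0$, depending on $\sigma$, with
\[ \|\Psi_0\|_\infty\leq1,\qquad\|\Psi_0\|_{\var}\leq t,\qquad\langle z_\sigma,\Psi_0\rangle=K_t(z_\sigma).\]
Put $\varepsilon_l=\nu^{-l/m}$. Apply Lemma~\ref{lem:approx} with $\varepsilon_1,\dots,\varepsilon_m$ in turn, each time to the previous remainder. This is allowed if $g\geq CM^2t_0\nu$. We obtain sets $\cM_l$ of size at most $Ct/\varepsilon_l$, maps $J_l$, and remainders
\[ \Psi_l=\Psi_{l-1}-J_l(\Psi_{l-1}|_{\cM_l})\]
that satisfy, for $0\leq l\leq m$,
\begin{equation}\label{eq:remainders}
\|\Psi_l\|_\infty\leq C,\qquad\max_e\E\|\Psi_l(e)\|\leq C\varepsilon_l,\qquad\E\|\Psi_l\|_{\var}\leq Ct .
\end{equation}
Choose $C'\geq1$ so that $|\cM_l|\leq C'\nu t$ for all $l$, and set
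\[ Q(t)=\sum_{i=1}^\nu\int_0^{C'\nu t}K_s(z_i)^2\,\frac{ds}{s^2}.\]

\emph{The terms involving $J_l$.} Test Lemma~\ref{lem:approx}(a) on an element $c$ that has $s$ nonzero components, each of norm $1$. We find that any $s$ components of $J_l^*z$ have norms of sum at most $CK_s(z)$. So the $s$-th largest is at most $CK_s(z)/s$, and
\[ \|J_l^*z\|_2^2\leq C\int_0^{|\cM_l|}K_s(z)^2\,\frac{ds}{s^2}.\]
Since the spaces $E_e$ have type $2$, it follows that $\E\|J_l^*z_\sigma\|_2^2\leq CQ(t)$. On the other hand, \eqref{eq:remainders} gives
\[ \E\big\|\Psi_{l-1}|_{\cM_l}\big\|_2^2\leq C|\cM_l|\varepsilon_{l-1}\leq Ct\nu^{1/m}.\]
By the Cauchy--Schwarz inequality,
\[ \E\big|\langle z_\sigma,J_l(\Psi_{l-1}|_{\cM_l})\rangle\big|\leq C\big(t\nu^{1/m}Q(t)\big)^{1/2}.\]

\emph{The last remainder.} For any decomposition $z_i=z^0+z^1$, \eqref{eq:remainders} gives
\[ \E|\langle z_i,\Psi_m\rangle|\leq C\big(\nu^{-1}\|z^0\|_1+t\|\Phi z^1\|_\infty\big).\]
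Therefore
\[ \E|\langle z_\sigma,\Psi_m\rangle|\leq\frac C\nu\sum_iK_{\nu t}(z_i)\leq C\Big(\frac1\nu\sum_iK_{\nu t}(z_i)^2\Big)^{1/2}\leq C\big(tQ(t)\big)^{1/2},\]
where the last step uses the monotonicity of $K_s/s$.

Adding these estimates and applying Kahane's inequality to the norm $K_t$, we obtain
\[ \E K_t(z_\sigma)^2\leq C\nu^{1/m}\,t\,Q(t)\qquad(t\leq t_0).\]
By Fubini's theorem,
\begin{align*}
\E\int_0^{t_0}K_t(z_\sigma)^2t^{-2-2/m}dt
&\leq C\nu^{1/m}\sum_i\int_0^\infty\frac{K_s(z_i)^2}{s^2}\int_{s/(C'\nu)}^\infty t^{-1-2/m}\,dt\,ds\\
&\leq C\nu^{3/m}\sum_iN(z_i)^2 .
\end{align*}
By \eqref{eq:tail}, the rest of $\E N(z_\sigma)^2$ is at most $2\E\|z_\sigma\|_2^2\leq2A^2\sum_i\|z_i\|_2^2$. This proves the bound on $\tau_\nu$.
\end{proof}

\subsection{Understanding the graphs at one scale}\label{subsec:scale}
We return to the construction of \S\ref{subsec:construction}. Fix $j\leq n$, and drop the index $j$ from $S_j,S_j',H_j,T_j,k_j,R_j$. By Lemma~\ref{lem:scaffold}(a), \S\ref{subsec:walks} applies with $\Delta=2d+6$ and $g=g_n$.

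Let $\psi(c)=1-|2c/k-1|$. If $\pi,\pi'$ are ports of the same block of $H$, with positions $u,v$, put
\[ \kappa(\pi,\pi')=\psi\big(\#\{a:u_a\leq v_{k/2}\}\big)\in[0,1].\]
Then $\kappa(\pi,\pi)=1$. By Proposition~\ref{prop:connector}(b), $\kappa$ vanishes on two distinct ports of the same vertex with indices in $I_0$. By Proposition~\ref{prop:connector}(a), $\kappa(\pi,\pi')$ changes by at most $2/k$ when $\pi$ moves along an edge of the connector.

With the vectors of \eqref{eq:james}, we have $\kappa(\pi,\pi')=b_{\pi'}(a_\pi)$, where
\[ a_\pi=\sum_{a=1}^k\big(\psi(a)-\psi(a-1)\big)\zeta_{u_a},\qquad b_{\pi'}=\zeta^*_{v_{k/2}} .\]
Here $\|a_\pi\|\leq2A_0$ and $\|b_{\pi'}\|\leq A_0$. Let $Z_0$ be the span of the finitely many $\zeta_s$ involved.

Call the vertices of $H$ \emph{terminals}, and the other vertices of $S$ \emph{ordinary}. Call the edges in the spines of level $j$ \emph{thick}, and the other edges of $S$ \emph{thin}. Each thin edge at a terminal $v$ \emph{represents} a port of $v$: the port $(v,i)$ is represented by the port edge leading to it, and by the edge of $H$ with label $i$ at $v$ if there is one.

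Attach the space $\C$ to thin edges and $Z_0$ to thick edges. When a walk passes through an ordinary vertex, apply the identity. When it passes through a terminal, apply
\begin{itemize}
\item the identity of $Z_0$, from a thick edge to a thick edge;
\item $c\mapsto ca_\pi$, from a thin edge representing $\pi$ to a thick edge;
\item $b_{\pi'}$, from a thick edge to a thin edge representing $\pi'$;
\item $\kappa(\pi,\pi')$, from a thin edge representing $\pi$ to one representing $\pi'$.
\end{itemize}
For an admissible walk between ordinary vertices, the composition is a number in $[0,1]$, its \emph{weight}. It is the product of the numbers $\kappa(\pi,\pi')$ over the visits of the walk to the blocks, where $\pi$ and $\pi'$ are the ports by which it enters and leaves. The trivial walk has weight $1$. For a general admissible walk, the composition has norm at most $2A_0^2$.

For ordinary vertices $x,y$ define
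\[ \varphi(x,y)=\sum_p\Big(1-\frac{|p|}R\Big)_+\mathrm{weight}(p),\]
where $p$ ranges over the admissible walks from $x$ to $y$ and $|p|$ is the number of edges.

\begin{lem}\label{lem:slow}
We have $\varphi(y,y)=1$, and $\varphi(x,y)=0$ if $d_S(x,y)\geq R$. If $x$ and $x'$ are adjacent in $S'$, then $|\varphi(x,y)-\varphi(x',y)|\leq3/k$.
\end{lem}
\begin{proof}
By \eqref{eq:unique}, at most one admissible walk of length at most $2R$ joins two given vertices. The first two assertions follow. For the third, recall that $R=k(|T|+3)$. It is enough to match the admissible walks from $x$ to $y$ with those from $x'$ to $y$, ignoring some walks of weight zero, so that lengths change by at most $|T|+3$ and weights by at most $2/k$. There are three cases.

If $xx'$ is an edge of $S$, we add or remove this edge at the beginning of the walk. The weight does not change.

Suppose that $xx'$ is an edge of a connector. A walk from $x$ either leaves the block by some port $\pi$, along an edge of $H$ or through the vertex $\pi$, or it does not begin with the port edge of $x$. We regard the latter as leaving through the vertex $\pi=x$. Its weight is $\kappa(x,\pi)$ times the weight of the rest of the walk. The walks from $x$ and from $x'$ are described by the same choices of $\pi$, of the way of leaving, and of the rest. Matching them accordingly changes the weight by at most $2/k$ and the length by at most $|T|+1$.

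Suppose finally that $xx'$ is the bridge of an edge $vv'$ of $H$, where $x$ is a port of $v$ and $x'$ a port of $v'$. Consider the walks that begin with $x,v,v'$. The passage through $v$ has weight $1$, and the edge $vv'$ represents $x'$ at $v'$. If such a walk continues to $x'$, delete its first three edges; otherwise, replace its first two edges by $x'v'$. This preserves the weight. We obtain exactly the walks from $x'$ that do not begin with $x',v',v$, except those that begin with $x'v'$ followed by another edge of $H$. These exceptions have weight zero, because $\kappa$ vanishes on distinct ports of $v'$ with indices in $I_0$. Exchanging the roles of $x$ and $x'$ matches the remaining walks.
\end{proof}

We now put this kernel in the setting of \S\ref{subsec:approx}. Let $\theta$ be the nilpotent shift on $\ell_2^R$ and $\eta=R^{-1/2}(1,\dots,1)$, so that
\[ \langle\theta^\ell\eta,\eta\rangle=(1-\ell/R)_+ .\]
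Take $E_e=\ell_2^R$ for thin edges and $E_e=\ell_2^R(Z_0)$ for thick edges, and tensor each of the operators above with $\theta$. The assumptions of \S\ref{subsec:approx}, in particular \eqref{eq:system}, hold with an absolute constant $A$.

For an ordinary vertex $x$, let $\xi_x\in E$ be equal to $\eta$ on the oriented edges leaving $x$, and to $0$ elsewhere. For an ordinary vertex $y$, choose an oriented edge $e_y$ leaving $y$, and put
\[ \ell_y(z)=\langle z(e_y),\eta\rangle+\sum_{e\text{ entering }y}\langle\theta\,(\Phi z)(e),\eta\rangle .\]
The first term accounts for the trivial walk. Expanding $\Phi$, we get
\begin{equation}\label{eq:factor}
\ell_y(\xi_x)=\varphi(x,y),\qquad\|\xi_x\|_1\leq\Delta,\qquad|\ell_y(z)|\leq\|z\|_2+\Delta\|\Phi z\|_\infty .
\end{equation}

\subsection{Proof of the main theorem}\label{subsec:proof}
It remains to choose $g_n$ and to prove (ii). The constants $\Delta$ and $A$ are now absolute. For each $m\geq3$, choose $\nu_m\geq2$ with $C_m\leq\nu_m^{1/m}$. We require that
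\[ g_n\geq g_0(m,\Delta,A,\nu_m,R_j)\qquad\text{for all }3\leq m\leq n\text{ and }j\leq n .\]
This fixes the sequence $(\cG_n)$, independently of $p$.

Let $p<2$, which we may assume to be larger than $1$. Choose $m$ with $1/p>1/2+3/m$, and write $\nu=\nu_m$. From here on $C$ depends only on $m$.

Let $n\geq m$ and $j\leq n$. Let $N$ be the norm that Proposition~\ref{prop:norm} gives on the space $E$ of \S\ref{subsec:scale}. By \eqref{eq:factor}, $N(\xi_x)\leq C$ and $|\ell_y(z)|\leq CN(z)$. Define a second norm
\[ N'(z)=\max\Big(\max_y|\ell_y(z)|,\ 2^{-j^2}N(z)\Big),\]
and let $X_{n,j}$ be the complex interpolation space $[(E,N),(E,N')]_{1/m}$. Interpolating with the trivial bound $\tau_\nu(E,N')\leq\sqrt\nu$ gives
\begin{equation}\label{eq:type}
\tau_\nu(X_{n,j})\leq C_m\nu^{3/(2m)}\nu^{1/(2m)}\leq\nu^{3/m}.
\end{equation}

Let $u,v$ be adjacent in $\cG_n$. By Lemmas~\ref{lem:scaffold}(b) and~\ref{lem:slow},
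\[ \max_y|\ell_y(\xi_u-\xi_v)|\leq3c_j/k_j\leq2^{-j^2}.\]
So $N'(\xi_u-\xi_v)\leq C2^{-j^2}$, and
\begin{equation}\label{eq:upper}
\|\xi_u-\xi_v\|_{X_{n,j}}\leq N(\xi_u-\xi_v)^{1-1/m}N'(\xi_u-\xi_v)^{1/m}\leq C2^{-j^2/m}.
\end{equation}

Now let $d_{\cG_n}(u,v)\geq c_j'R_j$. By Lemmas~\ref{lem:scaffold}(c) and~\ref{lem:slow}, $\ell_v(\xi_v-\xi_u)=1$. The functional $\ell_v$ has norm at most $C$ for both $N$ and $N'$, hence on $X_{n,j}$. Therefore
\begin{equation}\label{eq:lower}
\|\xi_u-\xi_v\|_{X_{n,j}}\geq1/C .
\end{equation}

Let $X$ be the $\ell_2$-sum of all the spaces $X_{n,j}$ with $n\geq m$ and $j\leq n$. These are finite dimensional, so $X$ is reflexive. By \eqref{eq:type} and \S\ref{subsec:reminders}, $X$ has type $p$.

For $n\geq m$, let $F_n(u)$ have component $\xi_u$ in each $X_{n,j}$, $j\leq n$, and $0$ in the other summands. For $n<m$, let $F_n=0$. By \eqref{eq:upper}, the maps $F_n$ are uniformly Lipschitz.

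Fix $J\geq m$. Suppose that $d_{\cG_n}(u,v)$ exceeds the numbers $c_j'R_j$ for $j\leq J$, as well as the diameters of $\cG_1,\dots,\cG_J$. Then $n>J$, and \eqref{eq:lower} gives $\|F_n(u)-F_n(v)\|\geq\sqrt J/C$. So $(F_n)$ is a coarse embedding. \qed

\begin{proof}[Proof of Corollary~\ref{cor:geometry}]
Choose a vertex $o_n$ in each $\cG_n$, and join $o_n$ to $o_{n+1}$ by an edge. The resulting graph contains each $\cG_n$ isometrically, so by (i) it embeds coarsely into no superreflexive space. The maps $F_n$ above take values in disjoint sets of summands of $X$. Hence sending $u\in\cG_n$ to $(F_n(u)-F_n(o_n),n)$ defines a coarse embedding into $X\oplus_2\C$.
\end{proof}

\section{Consequences for the duality}\label{sec:duality}

Consider the duality of \cite{dlS} with exponent $2$. The polar of a class $\mathcal B$ of operators between subspaces of $L_2$ spaces consists of the spaces $Y$ with $\|S\otimes\mathrm{id}_Y\|\leq1$ for all $S\in\mathcal B$. Its bipolar consists of the operators that are contractive with values in all these spaces.

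Let $P_n$ be the operator that recovers $f-\bar f$ from the differences of $f$ along the edges of $\cG_n$, so that $\|P_n\otimes\mathrm{id}_Y\|^2=\gamma(\cG_n,Y)$. For $\alpha>0$ and $\nu\geq2$, let $S_{\alpha,\nu}\colon\ell_2^\nu\to L_2(\{-1,1\}^\nu)$ be the operator $a\mapsto\nu^{-\alpha}\sum_ia_i\sigma_i$.

\begin{cor}
If the polar of $\mathcal B$ contains only superreflexive spaces, then there is $c>0$ such that all the operators $cP_n$ lie in the bipolar of $\mathcal B$. In contrast, for every $\alpha>0$ there is $\nu$ such that no $c>0$ has this property for $\mathcal B=\{S_{\alpha,\nu}\}$.
\end{cor}
\begin{proof}
A polar is stable under $\ell_2$-sums. If $\gamma(\cG_n,Y)$ were unbounded as $n$ varies and $Y$ ranges over the polar, an $\ell_2$-sum of such spaces would contradict Theorem~\ref{thm:main}(i).

For the second assertion, take $m\geq3$ with $3/m\leq\alpha$, and $\nu=\nu_m$. By \eqref{eq:type}, the space $X$ of \S\ref{subsec:proof} is in the polar of $S_{\alpha,\nu}$. Since $(\cG_n)$ embeds coarsely into $X$, the constants $\gamma(\cG_n,X)$ are unbounded.
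\end{proof}

Our proof loses a little type in Proposition~\ref{prop:norm}, and again in the final interpolation. It does not decide the endpoint.

\begin{que}
Can a super-expander embed coarsely into a Banach space of type $2$?
\end{que}

\end{document}
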